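\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage{hyperref}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Area}{Area}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\H}{\mathbb H}
\renewcommand{\P}{\mathscr P}
\newcommand{\B}{\mathscr B}
\newcommand{\D}{\mathscr D}
\newcommand{\M}{\mathscr M}
\newcommand{\V}{\mathscr V}
\newcommand{\X}{\mathscr X}
\newcommand{\Sol}{\mathscr S}
\newcommand{\del}{\partial}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
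\numberwithin{equation}{section}

\title{Links, minimal surfaces and the HOMFLYPT polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a generic oriented link in the sphere at infinity of $\H^4$. We prove that the HOMFLYPT polynomial of $L$ is a weighted sum over the minimal surfaces, of all genera, with ideal boundary $L$. The weight of a surface is determined by its Morse index, its Euler characteristic and its double points. In particular, the signed counts of minimal discs bounded by a knot are the coefficients of its HOMFLYPT polynomial at $z=0$, as conjectured by Fine. In higher genus the weights cannot be omitted: Fine's conjecture fails for the trefoil in genus one, and the unweighted count is not a link invariant. We also show that a generic trefoil bounds minimal surfaces of arbitrarily large genus.
\end{abstract}

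\tableofcontents

\section{Introduction}

\subsection{Overview and discussion}

Let $L\subset S^3=\del\H^4$ be a generic oriented link. We will show that \emph{the minimal surfaces with ideal boundary $L$, correctly weighted, add up to the HOMFLYPT polynomial of $L$}.

Fine \cite{Fine} proved that the signed number of minimal discs bounded by a generic knot is a knot invariant, and computed it for the unknot. He proposed that surfaces of any topology should give link invariants in the same way, and that these should be related to the HOMFLYPT polynomial. The precise conjecture is recorded by Schettini Gherardini and Usula \cite{SU}, who give numerical evidence for it in the case of discs. It says that the signed number of minimal surfaces of genus $g$, with $d$ double points counted with sign, is the coefficient of $z^{2g}a^{2(g+d)}$. To our knowledge, invariance was known only for discs, and the count had not been determined for any non-trivial knot.

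We prove the conjecture in genus zero, disprove it in genus one, and prove a corrected formula for all genera and all links. One question is left open. The weight of a double point is defined geometrically to all orders, but we evaluate it in closed form only to the order needed for knots up to genus three.

The article is organised as follows. \S\ref{compactness} describes how minimal surfaces degenerate and \S\ref{fredholm} sets up the Fredholm theory. \S\ref{walls} proves that a weighted count is a link invariant. \S\ref{gluing} shows that this invariant obeys the skein relation. \S\ref{consequences} computes the weights and proves the corollaries.

\subsection{Statement of main result}

A \emph{filling} of $L$ is a branched minimal surface $\Sigma\to\H^4$ of finite topology which extends to a compact surface in $\overline{\H}^4$. Near the boundary this extension must be a $C^1$ embedding, transverse to $S^3$, with oriented boundary $L$. Fillings are oriented and may be disconnected. An immersed filling is \emph{non-degenerate} if it has no non-zero bounded Jacobi field, and $\ind\Sigma$ is its Morse index. A transverse double point $p$ has a sign $\epsilon_p$ and a pair of oriented tangent planes $\theta_p$. We put $d(\Sigma)=\sum\epsilon_p$; the self-linking number of \cite{Fine} is $2d$.

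We normalise the HOMFLYPT polynomial by
\[
a^{-1}\P_{L_+}-a\P_{L_-}=z\P_{L_0},\qquad \P_{\mathrm{unknot}}=U:=\frac{a^{-1}-a}{z}.
\]
We use $a$ and $U$ as the variables and write $t=U^{-2}$. If $L$ has $c$ components then $\P_L\in U^c\,\Z[a^{\pm2},t]$.

Let $\theta=(P,Q)$ be a pair of transverse oriented planes in $\R^4$. A \emph{bubble} for $\theta$ is a complete, connected, embedded minimal surface of finite total curvature with two ends, asymptotic to translates of $P$ and $Q$. An example is $\{z_1z_2=1\}\subset\C^2$. The set $\B$ of pairs which admit a bubble lies in a countable union of hypersurfaces (Lemma~\ref{bad-angles}). For $\theta\notin\B$, let $N_h(\theta)$ be the signed number of connected minimal surfaces of genus $h$ in the Euclidean unit ball whose boundary is the Hopf link $(P\cup Q)\cap S^3$ (see \S\ref{hopf}). Put $N_\theta=\sum_h N_h(\theta)t^h$.

\begin{theorem}\label{main}
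The following hold for a residual set of smooth oriented links $L\subset S^3$.
\begin{enumerate}
\item Every filling of $L$ is a non-degenerate immersion whose self-intersections are transverse double points with $\theta_p\notin\B$. There are finitely many fillings of each Euler characteristic.
\item As power series in $U^{-1}$,
\begin{equation}\label{formula}
\P_L=\sum_{\Sigma}(-1)^{\ind\Sigma}\,U^{\chi(\Sigma)}\prod_{p}\Big(a^{2\epsilon_p}(1-t)+t\big(1-N_{\theta_p}\big)\Big).
\end{equation}
The sum is over all fillings of $L$ and the product is over the double points of $\Sigma$.
\end{enumerate}
Moreover, for every $\theta\notin\B$ the series $N_\theta$ is a polynomial, and $N_\theta\equiv1\pmod{t^3}$.
\end{theorem}

So, modulo $t^4$, a double point has weight $a^{\pm2}(1-t)$. We call the links of Theorem~\ref{main} \emph{generic}. For a generic knot $K$, let $n_{g,d}$ be the sum of $(-1)^{\ind\Sigma}$ over fillings of genus $g$ with $d(\Sigma)=d$. Let $\delta_d$ be the same sum for discs, with each disc multiplied by its total number of double points. Write $P_K(a,z)=\P_K/U$.

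\begin{corollary}\label{knots}
Let $K$ be a generic knot.
\begin{enumerate}
\item $\sum_d n_{0,d}\,a^{2d}=P_K(a,0)$.
\item $\sum_d(n_{1,d}-\delta_d)\,a^{2d}$ is $(a^{-1}-a)^2$ times the coefficient of $z^2$ in $P_K$.
\item If $K$ is a right-handed trefoil then $n_{1,2}$ is odd, whereas the conjecture predicts $n_{1,2}=0$.
\item If $K$ is a trefoil then it bounds minimal surfaces of arbitrarily large genus.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{unlink}
There are two generic two-component unlinks with the following properties. The first has no connected filling. For the second, the signed number of annuli with $d=0$ is $2$, and the number of connected genus one fillings with $d=0$ is odd.
\end{corollary}

Our signs come from the Morse index, as in White's degree theory, whereas \cite{Fine} describes signs through a determinant line. We do not compare the two. The parity statements show that no choice of signs can rescue either the conjecture or the invariance of the unweighted count.

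We have not proved that $N_\theta=1$ to all orders. By \S\ref{weights} this would follow if every bubble had genus zero. That is an analogue in codimension two of Schoen's characterisation of the catenoid \cite{Schoen}, and appears to be open; see Lee \cite{Lee}.

\subsection{Why double points carry a weight}

This subsection is heuristic and is not used later. In \cite[\S1.3]{Fine} it is argued that nodes should form only in codimension two. However, in a one-parameter family two sheets of a surface can become tangent along a direction. Their tangent planes then span an $\R^3$, and Hoffman and Osserman \cite{HO} found a catenoid in $\R^4$ whose ends are parallel to any such pair of planes. So necks can form in codimension one.

Suppose that the gap between the sheets, along the common direction, is $s+x^2$. For $s>0$ a balancing calculation suggests a single neck, of index one, contributing a factor $1-t$. For $s<0$ there are two double points, and between them one expects a chain of any number of necks, of even index, contributing $(1-t)^{-1}$. The two sides agree if the pair of double points has weight $(1-t)^2$.

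\subsection{Remarks on the proofs}

We never construct these necks. Instead we show, by induction on the Euler characteristic, that the jump in the count depends only on the germ of the two sheets. At a transverse double point the jump is then read off from round Hopf links, which is where $N_\theta$ comes from. At a tangency it is a universal series, which we absorb into the weight. This gives a link invariant containing one unknown series.

To identify the invariant we stretch a sphere meeting the link in four points. We use four rays for which the two possible limiting cones have equal density, so that monotonicity prevents anything from happening in the stretched region. The invariant then factors through a module of rank two and must satisfy a skein relation. The unknot, the unlink and a Hopf link determine the relation, and with it the unknown series. All of this is done for compact surfaces in convex domains; the ideal boundary is restored at the end.

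\subsection{Context: counting minimal surfaces and holomorphic curves}

Degree theory for minimal surfaces begins with Tomi and Tromba \cite{TT}. We use the version of White \cite{White87,White26}. The index calculation at branch points goes back to B\"ohme and Tromba \cite{BT}. The asymptotic problem was introduced by Anderson \cite{Anderson}, and its degree theory in $\H^3$ is due to Alexakis and Mazzeo \cite{AM}. Nguyen \cite{Nguyen} studied fillings of round Hopf links by means of monotonicity.

Ekholm and Shende \cite{ES} obtain the HOMFLYPT polynomial from holomorphic curves with Lagrangian boundary in the resolved conifold. Their work motivated Fine's conjecture, but we do not use it. Deducing a skein relation from a two-dimensional space attached to the four-punctured sphere is Witten's argument in Chern--Simons theory \cite{Witten}.

\section{Convergence of minimal surfaces}\label{compactness}

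We use the Klein model, in which geodesics are straight. A \emph{body} is a compact convex domain $\Omega\subset\H^4$ with smooth boundary whose second fundamental form has rank at least two everywhere. Until \S\ref{gluing}, links lie in the boundary of a body and fillings are compact, with no closed components. They lie in $\Omega$ by the convex hull property. Non-degeneracy and index refer to the Dirichlet problem. Links are of class $C^{2,\alpha}$, by which we mean the separable closure of the smooth links in that norm.

The \emph{order} of a filling of a $c$-component link is the non-negative integer
\[
o(\Sigma)=\tfrac12(c-\chi(\Sigma)).
\]
Everything in this section applies equally in $\R^4$, and to sequences of metrics of constant curvature in $[-1,0]$.

\subsection{Standard tools}

\paragraph{Monotonicity.} Let $\ell_x(\Gamma)$ be the length of the radial projection of $\Gamma$ to the unit sphere at $x$. If $\Sigma$ fills $\Gamma$ then
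\begin{equation}\label{visual}
\Area(\Sigma\cap B_r(x))\leq(\cosh r-1)\,\ell_x(\Gamma)
\end{equation}
for all $x$ and $r$, with $r^2/2$ replacing $\cosh r-1$ in $\R^4$. So the density at $x$ is at most $\ell_x(\Gamma)/2\pi$, and equality holds only for cones with vertex $x$ \cite{Anderson,EWW,CG}. By exhaustion, \eqref{visual} also holds for ideal boundaries.

\paragraph{Gauss--Bonnet.} If $A$ is the second fundamental form and $b$ is the total branching order, then
\begin{equation}\label{GB}
\tfrac12\int_\Sigma|A|^2+2\pi b\leq\int_\Gamma|\kappa_\Gamma|-2\pi\chi(\Sigma).
\end{equation}

\paragraph{Allard's theorems.} Suppose minimal surfaces converge as varifolds, and that a tangent cone of the limit is a plane of multiplicity one. Then near that point the limit is smooth and the convergence is smooth. The same holds for a half-plane at the boundary, with $C^{2,\alpha}$ convergence if the boundaries converge in $C^{2,\alpha}$ \cite{Allard}.

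Such limits are also cycles mod $2$ relative to their boundary \cite{White09}. The link of a limiting cone without boundary therefore has no triple junctions, and so
\begin{equation}\label{mod2}
\text{a limiting cone without boundary and of density less than $2$ is a plane.}
\end{equation}

\paragraph{Twistor lifts.} An oriented plane $P\subset\R^4$ is a point $(P_+,P_-)\in S^2\times S^2$. If $P_+=Q_+$ or $P_-=Q_-$ then $P$ and $Q$ are complex lines for one orthogonal complex structure, and so are equal or transverse. The two twistor lifts of a minimal surface are $J$-holomorphic \cite{EeS}, with energy controlled by the area and $\int|A|^2$.

Suppose that immersed surfaces $\Sigma_i$ converge to an immersed surface $\Sigma$, with a bounded amount of curvature concentrating at one point. By Gromov compactness \cite{Fish}, the lifts converge to those of $\Sigma$ together with covers of the twistor fibres, of total degrees $k_\pm\geq0$. Connected pieces have connected limits. The vertical tangent bundles pull back to $T\Sigma\otimes\nu^{\pm1}$, where $\nu$ is the normal bundle. Also, $2d$ plus the Euler number of $\nu$ relative to a boundary framing depends only on the framed boundary. Hence
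\begin{equation}\label{degrees}
\chi(\Sigma)-\chi(\Sigma_i)=k_++k_-,\qquad 2\,|d(\Sigma)-d(\Sigma_i)|=|k_+-k_-|.
\end{equation}

\subsection{Compactness}

\begin{proposition}\label{compact}
Let $\Sigma_i$ fill $\Gamma_i\subset\del\Omega_i$, where $\Omega_i\to\Omega$ smoothly, $\Gamma_i\to\Gamma$ in $C^{2,\alpha}$, and $o(\Sigma_i)$ is bounded. Then a subsequence converges to a filling $\Sigma$ of $\Gamma$ with $o(\Sigma)\leq o(\Sigma_i)$. Near $\Gamma$ the surfaces are embedded, transverse to the boundary of the body, and converge in $C^{2,\alpha}$. In the interior they converge smoothly, as immersions, away from finitely many branch points and multiple points of $\Sigma$.
\end{proposition}

\begin{proof}
By \eqref{visual} and \eqref{GB}, the area, total curvature and branching are bounded. The small-curvature estimate and removal of singularities then give a subsequence converging, away from a finite set, to a branched minimal surface (the concentration theorem, see \cite{WhiteLectures}).

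Let $q\in\Gamma$. The limit has finite total curvature, so near $q$ it is a union of punctured discs and punctured half-discs. Only two boundary arcs end at $q$, so there is exactly one half-disc. All of these extend over $q$, the half-disc as a $C^{2,\alpha}$ conformal harmonic map \cite{DHT}. The distance to $\del\Omega$ is concave, and so superharmonic on each piece. On a disc it would have an interior zero and hence vanish identically, which the rank condition forbids. On the half-disc, Hopf's lemma shows that the map is unbranched and transverse to $\del\Omega$. So the limit is embedded with multiplicity one near $\Gamma$, and Allard's boundary theorem applies.

Every component of the limit has boundary and so has multiplicity one. By Allard's theorem the exceptional points are branch points or multiple points. Near one of them $\Sigma$ is a union of $l$ discs, whilst $\Sigma_i$ is a surface with $l$ boundary circles and no closed component. This gives $\chi(\Sigma_i)\leq\chi(\Sigma)$.
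\end{proof}

The proof of convergence is local, and we will also use it on open sets where area and total curvature are bounded.

\subsection{Bubbles}

Let $\B_n$ be the set of transverse pairs admitting a bubble of genus at most $n$.

\begin{proposition}\label{bubble}
Suppose that minimal surfaces $S_i$ converge as varifolds to two embedded discs which meet transversely at $p$, with tangent planes $\theta=(P,Q)$. Suppose that no subsequence converges smoothly near $p$. Then there is a bubble for $\theta$ which, along a subsequence, is diffeomorphic to the part of $S_i$ in a small ball about $p$. In particular, $\B_n$ is closed in the space of transverse pairs.
\end{proposition}

\begin{proof}
If $S_i$ has a branch point near $p$, call it $p_i$ and put $\varepsilon_i=0$. Otherwise let $p_i$ maximise $|A|$ near $p$ and put $\varepsilon_i=|A(p_i)|^{-1}$. In either case $p_i\to p$ and $\varepsilon_i\to0$. In the second case the rescalings by $\varepsilon_i^{-1}$ converge to a complete non-flat surface $S$, which has density at least $2$ at infinity by \eqref{mod2}. So in both cases monotonicity shows that rescalings about $p_i$, at any scales $r_i\to0$ with $r_i/\varepsilon_i\to\infty$, converge to cones of density $2$.

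Fix small $\eta,r>0$. Let $r_i$ be the least radius such that, in $B_r(p_i)\setminus B_{r_i}(p_i)$, the surface consists of two graphs over $P$ and $Q$ of slope at most $\eta$. Then $r_i\to0$, and $r_i>0$ if $p_i$ is a branch point.

Suppose that $r_i/\varepsilon_i\to\infty$. The cone at scale $r_i$ is a pair of planes close to $P$ and $Q$. These are transverse, so convergence to the cone is smooth away from the vertex. The two graphical annuli thus have almost round boundaries. By Gauss--Bonnet their total curvature tends to zero, if we let $i\to\infty$ and then shrink the outer radius. Their twistor lifts are then holomorphic cylinders of small energy, and so have small diameter \cite[Lemma~4.7.3]{MS}. Hence the cone is exactly $P\cup Q$, which contradicts the choice of $r_i$.

So there are no branch points and $r_i=O(\varepsilon_i)$. Since $\eta$ was arbitrary, $S$ has two embedded ends, with limiting tangent planes $P$ and $Q$, and it carries all the topology of $S_i$ near $p$. It is connected and embedded by monotonicity, since it is not a pair of planes. The logarithmic terms at its ends are opposite vectors lying in $P^\perp$ and $Q^\perp$, so they vanish. Thus $S$ is a bubble.

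For the last claim, given bubbles for $\theta_i\to\theta$, scale them down so that they converge to $P\cup Q$.
\end{proof}

\begin{lemma}\label{bad-angles}~
\begin{enumerate}
\item $\B$ is contained in a countable union of hypersurfaces.
\item A bubble of genus zero has $P_+=Q_+$ or $P_-=Q_-$.
\item There are no bubbles of genus one or two.
\end{enumerate}
\end{lemma}

\begin{proof}
A bubble is a harmonic map $\phi\colon C\setminus\{p,q\}\to\R^4$, where $C$ is a closed Riemann surface. Up to translation it is determined by $(C,p,q)$ and its two principal parts. Conformality is a real-analytic condition on these data. So the bubbles form a countable union of analytic manifolds, on each of which the map to $\theta$ has constant rank. We show that this map is never a submersion.

Translate so that the asymptotic planes pass through $0$. The end over $P$ is the graph of $B_P(x)/|x|^2+O(|x|^{-2})$ for a linear map $B_P\colon P\to P^\perp$, and similarly for $Q$. A variation through bubbles gives a Jacobi field asymptotic to $\dot P(x)$ and $\dot Q(x)$. The dilation Jacobi field is asymptotic to $2B_P(x)/|x|^2$ and $2B_Q(x)/|x|^2$. Green's identity for these two fields gives
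\[
\langle\dot P,B_P\rangle+\langle\dot Q,B_Q\rangle=0.
\]
It remains to exclude $B_P=B_Q=0$.

Let $f$ be the projection of $\phi$ along $Q$ to $P\cong\C$. It is harmonic on $C\setminus\{p\}$ with a simple pole at $p$, and $B_Q=0$ says that $df(q)=0$. Near $p$ write $\phi=\mathrm{Re}(v/\zeta+w\zeta)+\mathrm{const}+O(|\zeta|^2)$, where $v\cdot v=v\cdot w=0$. If $B_P=0$ then $w\in P\otimes\C$, so $w$ is a multiple of $v$. The holomorphic form $\del\bar f$ therefore vanishes at $p$. By Stokes's theorem, $\int_C\bar\del f\wedge\del\bar f$ is a multiple of the residue of $f\,\del\bar f$ at $p$, which is zero. So $f$ is meromorphic of degree one, contradicting $df(q)=0$. This proves part~1.

Apply \eqref{degrees} to a bubble of genus $h$ shrinking to $P\cup Q$. We find that its two Gauss maps have degrees $h$ and $h+2$. For $h=0$ one of them is constant, which proves part~2. For $h=1$ we would have a map of degree one from a torus to the sphere. (This case is in \cite{LS,Lee}.)

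For $h=2$ one Gauss map is the hyperelliptic covering. It ramifies at $p$ and $q$, because $\del\phi$ has no residues. So $K_C(2p+2q)=K_C^3$. This bundle is the product of the pull-backs of $\mathscr O(1)$ by the two Gauss maps. The second Gauss map is therefore given by sections of $K_C^2$, and is also invariant under the hyperelliptic involution $\iota$. Hence $\iota^*\del\phi$ is a constant multiple of $\del\phi$, and the pole at $p$ shows that the constant is $-1$. So $\phi\circ\iota+\phi$ is constant. The four remaining Weierstrass points then have the same image, contradicting embeddedness. (Compare the results on hyperelliptic surfaces in \cite{Lee}.)
\end{proof}

\subsection{Round Hopf links}\label{hopf}

Given a transverse pair $\theta$, let $\Gamma_\theta=(P\cup Q)\cap\del B$, where $B$ is a round ball centred at the intersection point. Its only disconnected filling is the pair of flat discs. Each circle projects from any point $x$ to a convex spherical curve, whose length is less than $2\pi$ unless $x$ lies inside its disc. By \eqref{visual}, every other filling has density less than $2$ everywhere, and so is embedded.

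By Propositions~\ref{compact} and~\ref{bubble}, a sequence of connected fillings of genus $h$ therefore has a smoothly convergent subsequence, unless $\theta$ admits a bubble of genus $h$. This remains true when $\theta$ and the curvature of the ambient metric vary along the sequence.

A compact, relatively open set of embedded minimal surfaces with given boundary has an integer degree. It equals $\sum(-1)^{\ind}$ when all the surfaces are non-degenerate, and it is constant under deformations of the boundary and metric which preserve compactness \cite{White87,White26}. We define $N_h(\theta)$ to be the degree of the connected fillings of genus $h$. It is locally constant on the complement of $\B_h$, and is the same for Euclidean and hyperbolic balls.

\section{Fredholm theory}\label{fredholm}

Fix a body $\Omega$. Let $\V=\V(\Omega)$ be the set of all fillings of links in $\del\Omega$, with the topology of convergence as varifolds and in $C^{2,\alpha}$ near the boundary. Write $\beta$ for the boundary map. By Proposition~\ref{compact}, $\beta$ is proper on $\{o\leq n\}$, and $\{o\geq k\}$ is open.

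With the finer topology of smooth convergence, the immersed fillings form a Banach manifold $\M$ on which $\beta$ is Fredholm of index zero \cite{White87}. Its tangent space is the kernel of the Jacobi operator $J$. As usual, we work in charts of graphs over smooth reference surfaces and links.

\subsection{Regular fillings and walls}

A double point is \emph{$n$-regular} if it is transverse with $\theta_p\notin\B_n$. It is a \emph{fold} if the tangent planes meet in a line, and the two second fundamental forms along this line have different components normal to $P+Q$. A fold is an isolated intersection. On one side of it there are two double points of opposite sign, and on the other there are none.

\begin{definition}
An immersed filling is \emph{$n$-regular} if all its self-intersections are $n$-regular double points. It is a \emph{wall point} if this holds with exactly one exception, which is either a fold or a transverse double point with $\theta_p\in\B_n$.
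\end{definition}

By Propositions~\ref{compact} and~\ref{bubble}, convergence in $\{o\leq n\}$ to an $n$-regular filling is smooth. Convergence to a wall point is smooth away from the exceptional double point. In particular the $n$-regular fillings are open in $\{o\leq n\}$.

\begin{proposition}\label{strata}
The wall points are covered by countably many Banach manifolds on which $\beta$ is Fredholm of index $-1$. Those with a fold form a hypersurface in $\M$. All other fillings which are not $n$-regular are covered by countably many Banach manifolds on which $\beta$ has index at most $-2$.
\end{proposition}

\begin{proof}
We use unique continuation in the following form.
\begin{equation}\label{UC}
\begin{minipage}{0.82\textwidth}
A Jacobi field defined off a finite set, whose Cauchy data vanish along a boundary arc of each component, is zero.
\end{minipage}
\end{equation}
It follows that, at finitely many distinct interior points, global Jacobi fields realise all $2$-jets of local Jacobi fields. Indeed, a functional on these jets which annihilates the global fields has the form $J\psi$, for a distribution $\psi$ with zero Cauchy data on the boundary. By \eqref{UC}, $\psi$ is supported at the chosen points, so the functional annihilates local Jacobi fields too.

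Thus the map sending an immersed filling with marked points to its $2$-jets at those points is a submersion. A double point has index $4-4=0$ and a triple point has index $6-8=-2$. At a double point, asking that the planes meet in a line is one more condition. Asking in addition that it is not a fold is a second, and $P=\pm Q$ is four conditions. By Lemma~\ref{bad-angles}, $\theta_p\in\B$ is at least one condition. Conditions at distinct double points are independent. This deals with immersions.

Near a branch point of order $m$, with conformal coordinate $\zeta$, the surface is an $(m+1)$-valued graph over its tangent plane, of size $O(|\zeta|^{m+2})$. A nearby surface with the same branching is obtained in two steps. First move the branch point and its tangent plane by an isometry, cut off away from that point; this uses $8$ parameters. Then take the graph of a normal field in the weighted H\"older space of fields which are $O(|\zeta|^{m+3/2})$.

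In the coordinate $\zeta$ the normal bundle is smooth, and so is $J$ after multiplication by the area density. The weight removes the $\R^2$-valued harmonic polynomials of degree at most $m+1$, a space of dimension $4m+6$. So the linearised Dirichlet problem has index $\sum(2-4m)\leq-2$, summed over the branch points. When the boundary values are left free it is surjective, by \eqref{UC}. The implicit function theorem gives the required manifolds, and countably many suffice by separability.
\end{proof}

\subsection{Boundary problems}

Our induction needs a class of boundary conditions which is preserved when we cut a surface down to a small ball. Let $E$ be a chart in the space of links. Near any filling, all surfaces are graphs in a fixed collar of $\del\Omega$. Their intersection with a smooth hypersurface inside the collar defines a \emph{trace} $\tr\Sigma$. This is continuous on $\{o\leq n\}$ and smooth on each manifold in Proposition~\ref{strata}.

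\begin{definition}
Let $\X$ be a separable Banach space. A \emph{problem} is an equation $F=y$, where $F$ maps an open subset of $\V\times\X$ to $E\times\X$ and locally has the form
\[
F(\Sigma,x)=(\beta\Sigma,x)-\Psi(\beta\Sigma,\tr\Sigma,x).
\]
Here $\Psi$ is smooth, with locally relatively compact image. In a \emph{one-parameter problem}, $\Psi$ depends on an additional real variable. The \emph{Dirichlet problem} is $F=\beta$.
\end{definition}

Such a map $F$ is locally proper on $\{o\leq n\}$, and on each of our manifolds it has the same index as $\beta$. At an immersed solution, the operator
\[
(\xi,\dot x)\mapsto\big(J\xi,\ dF(\xi,\dot x)\big)
\]
on normal fields is a compact perturbation of $(\xi,\dot x)\mapsto((J+\mu)\xi,\ \xi|_{\del},\ \dot x)$, which is an isomorphism for large $\mu$. This orients the problem in the sense of Leray and Schauder. For the Dirichlet problem, the sign of a non-degenerate solution is $(-1)^{\ind\Sigma}$.

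By Proposition~\ref{strata} and the Sard--Smale theorem, for generic $y$ the solutions of a problem are non-degenerate and $n$-regular for all $n$. For a one-parameter problem and generic $y$, all solutions are immersed, they are cut out transversely in $\M$, and they cross the fold locus transversely. The solution set $\Sol$ in $\{o\leq n\}$ then consists of an oriented $1$-manifold of $n$-regular points together with a closed countable set of wall points.

\section{Wall-crossing}\label{walls}

\subsection{Statement of main result of \S\ref{walls}}

Put $\omega_-=a^{-2}(1-t)+t$, and let $\omega_+\in a^2+t\,\Z[a^{\pm2}][[t]]$ be a series which we will choose. Define weights by
\[
w_p=\omega_{\epsilon_p}-tN_{\theta_p},\qquad W(\Sigma)=t^{o(\Sigma)}\prod_pw_p.
\]
When working modulo $t^{n+1}$ we discard fillings with $o>n$, and say ``regular'' for ``$n$-regular''. Then $W$ is defined and locally constant on the regular fillings.

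Let $\Sol$ be the solution set of a one-parameter problem with generic $y$. A \emph{box} is a compact subset of $\Sol$, equal to the closure of its interior, whose frontier is a finite set of regular points. Its \emph{flux} is the sum of the weights of these points, with the boundary orientation. Flux is additive, and vanishes for a box of regular points. Since the wall points form a closed countable set, any box can be cut into arbitrarily small boxes.

\begin{theorem}\label{cycle}
The series $\omega_+$ can be chosen so that every box has zero flux, for every body, every one-parameter problem and every $n$.
\end{theorem}

We prove the following statement by induction on $j$, choosing one more coefficient of $\omega_+$ at each step.
\begin{quote}
$(H_j)$\quad For every $k$, a box contained in $\{o\geq k\}$ has zero flux modulo $t^{k+j+1}$.
\end{quote}
The statement $(H_{-1})$ is trivial. Fix $j\geq0$ and assume $(H_{j-1})$. It has the following consequence, by the usual cobordism argument.
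\begin{equation}\label{degree}
\begin{minipage}{0.82\textwidth}
A problem whose solution set in $\{1\leq o\leq j\}$ is compact has a degree modulo $t^{j+1}$. This is the signed and weighted count of nearby solutions for a generic nearby $y$. It is invariant under homotopies with compact solution set.
\end{minipage}
\end{equation}

\subsection{The multiplicity of an arc}

Let $B$ be a small ball. Let $\D\subset\V(B)$ consist of the pairs of embedded discs which are close to totally geodesic discs through the centre. These are strictly stable and are determined by their boundary $\gamma$; we denote them by $D(\gamma)$. Near $\D$ define
\[
\lambda(S)=\|\tr S-\tr D(\beta S)\|^2_{L^2}.
\]
A small minimal graph over a collar is determined by its two boundary values. So, by unique continuation, $\lambda$ vanishes exactly on $\D$. All other fillings near $\D$ are connected and have $o\geq1$.

Let $\gamma_s$, $s\in[0,1]$, be an arc of links in $\beta(\D)$ such that $D(\gamma_0)$ and $D(\gamma_1)$ are regular. For small $\lambda_0>0$, no filling of $\gamma_0$ or $\gamma_1$ has $0<\lambda\leq\lambda_0$. The equations
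\begin{equation}\label{gate}
\beta S=\gamma_s,\qquad\lambda(S)=\lambda_0
\end{equation}
therefore form a problem in the unknowns $(S,s)$ to which \eqref{degree} applies. Let $e(\gamma)$ be its degree, oriented as part of the boundary of $\{\lambda\leq\lambda_0\}$. The \emph{multiplicity} of the arc is
\[
m(\gamma)=W(D(\gamma_1))-W(D(\gamma_0))+e(\gamma)\pmod{t^{j+1}}.
\]
By \eqref{degree} it is independent of $\lambda_0$, additive under concatenation, and invariant under homotopies through arcs with regular ends. For a generic arc it is the flux of the box $\{\lambda\leq\lambda_0\}$ in the Dirichlet problem. So $(H_{j-1})$ gives $m(\gamma)\equiv0\pmod{t^j}$.

\subsection{Locality}

Let $\Sigma$ be a wall point of order $k$ in the solution set of a one-parameter problem, with exceptional double point $p$. The nearby solutions of order $k$ form a smooth arc $\Sigma_s$. All other nearby solutions have higher order.

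\begin{lemma}\label{locality}
Let $B$ be a sufficiently small ball about $p$. Given a short piece of the arc near $\Sigma$, with regular ends, put $\gamma_s=\Sigma_s\cap\del B$. For generic small $\lambda_0$, the nearby solutions lying over this piece and having $\lambda\leq\lambda_0$ form a box with flux
\[
\pm\,t^k\Big(\prod_{q\neq p}w_q\Big)\,m(\gamma)\pmod{t^{k+j+1}}.
\]
\end{lemma}

Here $\lambda$ is evaluated on the part of a surface in $B$, and ``lying over'' refers to an extension of the coordinate $s$ which is given in the proof.

\begin{proof}
We first reduce to a problem on $B$, by Schwarz's alternating method. Choose a slightly smaller ball $B'$ such that $O=\Sigma\setminus B'$ is non-degenerate. By strict domain monotonicity of the eigenvalues, this excludes only countably many radii.

Let $S\in\V(B)$ be close to $\Sigma\cap B$, and let $\Gamma$ be a link close to $\del\Sigma$. There is a unique minimal surface near $O$ with boundary $\Gamma$ and $S\cap\del B'$. Let $\Theta(S,\Gamma)$ be its intersection with $\del B$. The two surfaces agree on the overlap exactly when
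\[
\beta S=\Theta(S,\Gamma).
\]
Every filling near $\Sigma$ arises in this way, since convergence is smooth away from $p$. The map $\Theta$ is compact, by interior regularity. So if we add $\Gamma$ to the variables $x$ and add this equation, we obtain a one-parameter problem on $B$ with the same solutions. The weights differ by the constant factor $t^k\prod_{q\neq p}w_q$.

The orientations differ by a constant sign. To see this, linearise and replace $J$ by $J+\mu$, with $\mu\geq0$. Consider the coupled system for a field on $S$ and a field on $O$. It is equivalent to the equation on the whole surface, together with the Dirichlet problem for the difference of the two fields on the overlap. The latter is invertible for all $\mu\geq0$. For large $\mu$, the maximum principle shows that the coupling can be scaled to zero through invertible operators. So the coupled system and the original one have corresponding orientations. Eliminating the field on $O$ at $\mu=0$ then contributes the sign $(-1)^{\ind O}$.

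Now write the problem on $B$ as $F(S,x)=y$, including the real parameter in $x$. Its solutions with $S\in\D$ form the arc $(D(\gamma_s),x_s)$. Reparametrise this arc so that $s$ is the restriction of a linear function $\sigma$ of $(\beta S,x)$. The restriction of $G=(F,\sigma)$ to $S\in\D$ is a local diffeomorphism, and is a compact perturbation of $(\beta,x)$. Composing $G$ with the inverse of this restriction, we obtain a map $G'$, of the form allowed in a problem, such that
\[
G'(S,x)=(\beta S,x)\quad\text{whenever }S\in\D.
\]
The equations $F=y$, $\sigma=s$ become $G'(S,x)=(\gamma_s,x_s)$. This changes orientations by another constant sign.

For $\tau\in[0,1]$ consider
\[
\tau G'(S,x)+(1-\tau)(\beta S,x)=(\gamma_s,x_s).
\]
In a small closed neighbourhood, the solutions $(S,x,s,\tau)$ form a compact set. For every $\tau$, those with $\lambda=0$ are precisely the original arc. So, for small $\lambda_0$, the solutions with $\lambda\leq\lambda_0$ stay in the interior of the neighbourhood. Since the ends of the arc are regular, no solution over an end has $0<\lambda\leq\lambda_0$.

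Adding the equation $\lambda=\lambda_0$ thus gives a homotopy to which \eqref{degree} applies. At $\tau=0$ it is \eqref{gate}. At $\tau=1$, for generic $\lambda_0$, its solutions are the frontier points of the box other than the two ends of the arc. The result follows.
\end{proof}

Any sufficiently small box near $\Sigma$ is a union of finitely many boxes as in Lemma~\ref{locality} and a box in $\{o\geq k+1\}$. The last of these has zero flux modulo $t^{k+j+1}$, by $(H_{j-1})$. So to prove $(H_j)$ it suffices to show that $m(\gamma)=0$ for short arcs in small balls.

\subsection{Proof of Theorem~\ref{cycle}}

We will deform germs of minimal surfaces as follows. A germ is a real-analytic graph over its tangent plane, and is determined by its Cauchy data along a line. By the Cauchy--Kovalevskaya theorem, we may interpolate linearly between analytic Cauchy data. Along the interpolation the surfaces exist in a ball of fixed radius.

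\paragraph{Transverse double points.} Suppose the discs meet transversely along the short arc $\gamma$. Use isometries to keep the double point at the centre of the ball, and then scale the Cauchy data of both discs to zero. The tangent planes do not change, so the ends of the arc remain regular. We may therefore assume that $\gamma_s=\Gamma_{\theta_s}$ is an arc of round Hopf links.

By \S\ref{hopf}, the fillings of these links lying outside the neighbourhood $\{\lambda<\lambda_0\}$ of the discs form a compact set of embedded surfaces. This set is a cobordism between \eqref{gate} and the connected fillings of $\gamma_0$ and $\gamma_1$. A connected filling of genus $h$ has order $h+1$. Hence $e(\gamma)=t(N_{\theta_1}-N_{\theta_0})$, and $m(\gamma)=0$ by the definition of $w_p$.

This proves $(H_j)$ near every wall point without a fold, whatever the coefficient of $t^j$ in $\omega_+$. In particular $m$ vanishes on any arc along which the discs are never tangent.

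\paragraph{Folds.} Define the multiplicity of a fold to be that of a short arc crossing the fold locus in the direction which creates double points. By the previous paragraph and homotopy invariance, this is well defined and locally constant along the fold locus in $\D$. By Lemma~\ref{locality}, applied to the Dirichlet problem, shrinking the ball changes it at most by a sign.

Any two germs of folds can be joined by a path of folds. To see this, choose oriented orthonormal frames $(e_1,e_2)$ of $P$ and $(e_1,e_2')$ of $Q$. Let $e_4$ be the unit normal to $P+Q$ in whose direction the first sheet is more curved along $e_1$ than the second. Changing the signs of $e_1,e_2,e_2'$ together if necessary, we can make $(e_1,e_2,e_2',e_4)$ positively oriented. Up to orientation-preserving isometry, this configuration is determined by the angle in $(0,\pi)$ between $e_2$ and $e_2'$. For a fixed configuration, the Cauchy data along $e_1$ which define a fold form a convex set.

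So all folds have the same multiplicity, up to sign. For $j=0$ it is zero, since $a^2a^{-2}=1$. For $j>0$, pick one fold and write its multiplicity as $m_jt^j$, with $m_j\in\Z[a^{\pm2}]$. Replace $\omega_+$ by $\omega_+-a^2m_jt^j$. This does not affect $(H_{j-1})$. Modulo $t^{j+1}$ it does not affect $e(\gamma)$, which counts surfaces with $o\geq1$. It changes the weight of the end with two double points by $-m_jt^j$. So this fold, and hence every fold, now has multiplicity zero. This proves $(H_j)$ and the theorem.\qed

\medskip

Call a link in $\del\Omega$ \emph{$n$-generic} if its fillings of order at most $n$ are $n$-regular and non-degenerate. There are then finitely many of them, and we put
\[
Z=\sum_\Sigma(-1)^{\ind\Sigma}U^{\chi(\Sigma)}\prod_pw_p=U^c\sum_\Sigma(-1)^{\ind\Sigma}W(\Sigma),
\]
where the last sum is taken modulo $t^{n+1}$.

\begin{corollary}\label{invariant}
The series $Z$ depends only on the oriented link type, and not on the body. For the unknot $\bigcirc$, the unlink and the two Hopf links,
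\[
Z(\bigcirc)=U,\qquad Z(\bigcirc\sqcup\bigcirc)=U^2,\qquad Z(H_\pm)=U^2\omega_\pm.
\]
\end{corollary}

\begin{proof}
For a fixed body, apply Theorem~\ref{cycle} to the Dirichlet problem along an isotopy. By compactness and the implicit function theorem, the fillings of an $n$-generic link persist under small changes of the link and the body, and no new ones appear. Every body is a limit of strictly convex bodies, and these form a connected set. So $Z$ is independent of the body.

A round circle bounds only its disc, by the convex hull property. Take two tiny round circles near opposite poles of a ball. A connected filling would contain a point $x$ of the equatorial hyperplane, where $\ell_x<2\pi$, contradicting \eqref{visual}. Finally, a round Hopf link gives $Z=U^2(w_p+tN_\theta)$.
\end{proof}

\section{Gluing and the skein relation}\label{gluing}

\subsection{Three non-compact problems}

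The first non-compact problem is the \emph{ideal} one of Theorem~\ref{main}. Its \emph{model end} is the geodesic cone from the origin over $L$. We compare it with the compact problem for the link $\Gamma_R$ in which this cone meets $\del B_R$.

For the other two, let $\mathscr C=\{x_4\geq|(x_1,x_2,x_3)|\}$. Consider the four rays in $\del\mathscr C$ through $(\pm1,0,0,1)$ and $(0,\pm1,0,1)$, the first two oriented inwards and the last two outwards. There are two ways to join the incoming rays to the outgoing ones by flat sectors. These give the model ends $C_1$ and $C_2$. Each is a union of two sectors of angle $\pi/3$.

Let $\Omega_{\mathrm{in}}\subset\R^4$ be $\mathscr C$ with its tip rounded off. Let $\Omega_{\mathrm{out}}\subset\H^4$ be a compact convex set which agrees with $\mathscr C$ near $0$ and is smooth elsewhere. We take both to be rotationally symmetric and to satisfy the rank condition.
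\begin{itemize}
\item An \emph{inner tangle} $T\subset\del\Omega_{\mathrm{in}}$ agrees with the four rays outside a compact set. Its fillings are minimal for the Euclidean metric.
\item An \emph{outer tangle} $T'\subset\del\Omega_{\mathrm{out}}$ agrees with the four rays near $0$. Its fillings are minimal for the hyperbolic metric.
\end{itemize}
In both cases we require a filling, near the end, to be a graph over $C_1$ or $C_2$ whose scale-invariant $C^{2,\alpha}$ norm tends to zero. We call $C_1$ or $C_2$ its \emph{type}. For small $\varepsilon$, the tangles $\varepsilon T$ and $T'$ combine to give a link $\Gamma^\varepsilon$ on the body $\varepsilon\Omega_{\mathrm{in}}\cap\Omega_{\mathrm{out}}$. We write $T\cup T'$ for its link type, and call the region $\varepsilon\ll|x|\ll1$ the \emph{neck}.

Let $\rho$ be a scale function. It is $1$ in the ideal problem and for $\Gamma_R$. It is $|x|$ on the ends of tangles, and $|x|+\varepsilon$ for $\Gamma^\varepsilon$. We measure a normal field $\xi$ by the supremum of the $C^{2,\alpha}$ norms of $\xi/\rho$ on balls of radius comparable to $\rho$, rescaled to unit size. We measure $\rho J\xi$ in the corresponding $C^\alpha$ norm.

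\begin{lemma}\label{ends}
Consider a sequence of fillings with $\chi$ bounded below, in one of these situations: a convergent sequence of ideal links or of tangles; the links $\Gamma_R$ with $R\to\infty$; the links $\Gamma^\varepsilon$ with $\varepsilon\to0$. Then, along a subsequence, the surfaces are graphs over one model on the end or neck, with norm tending uniformly to zero as we go deeper into that region. Elsewhere they converge, as in Proposition~\ref{compact}, to fillings of the limiting non-compact problems.
\end{lemma}

\begin{proof}
Consider first ideal links or $\Gamma_R$. Recentre at points of the surfaces tending to infinity, using half-space coordinates. The boundary curves converge to a horizontal line. Their convex hulls converge to the vertical plane over this line, or to the half of it bounded by a horocycle. The part of the link at Euclidean distance more than $\Lambda$ contributes $O(1/\Lambda)$ to $\ell_x$. So $\ell_x\to2\pi$ at interior points of this plane or half-plane. By \eqref{visual} the limit has multiplicity one, and Allard's theorems give convergence as graphs. There is a single sheet, because this is so near the boundary. In the remaining compact region, \eqref{visual} and \eqref{GB} bound the area and total curvature.

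Now consider tangles or $\Gamma^\varepsilon$. The rays contribute nothing to $\ell_0$ or to the total curvature of the boundary. So the area ratios about $0$ and the total curvature of the surfaces are bounded. Rescale at any sequence of scales going deeper into the end or neck. By Proposition~\ref{compact}, a subsequence converges to a branched minimal surface $S\subset\mathscr C\setminus\{0\}$ whose boundary is the four rays. The tangent cones of $S$ at $0$ and $\infty$ are surfaces of the same kind.

The link of such a cone is a union of geodesics in an open hemisphere. It has no closed component, and so consists of two short arcs joining incoming rays to outgoing ones. Thus each tangent cone is $C_1$ or $C_2$. These have the same density, and the boundary of $S$ is radial. By monotonicity, $S$ is itself $C_1$ or $C_2$. Allard's theorems give convergence as graphs. Since the range of scales is connected, the same model occurs throughout.
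\end{proof}

On the ends and necks there are barriers. In the ideal problem $J=\nabla^*\nabla+2+o(1)$, and we use the constant function $b=1$. On a sector $|\vartheta|\leq\pi/6$ we use
\[
b_\nu=|x|^\nu\cos2\vartheta,\qquad-\Delta b_\nu=(4-\nu^2)|x|^{-2}b_\nu,\qquad|\nu|<2.
\]
Note that $b_\nu$ is comparable to $|x|^\nu$. By Kato's inequality, these give maximum principles for $|\xi|$ on any surface as in Lemma~\ref{ends}. Let $\eta$ be a cut-off function, divided by $\rho$, which is supported on the compact \emph{cores} complementary to the end or neck. For large $\mu$ the barriers extend to strict supersolutions of the scalar comparison operator for $J+\mu\eta^2$, so this operator is invertible. It follows that $J$, with Dirichlet conditions along the tangle, is Fredholm of index zero and has finite Morse index. Its kernel is the same for all weights $|\nu|<2$.

\begin{lemma}\label{generic}
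For a residual set of smooth ideal links, inner tangles or outer tangles, every filling is non-degenerate and $n$-regular for all $n$. There are finitely many fillings of each Euler characteristic.
\end{lemma}

\begin{proof}
We perturb the boundary by ambient diffeomorphisms, compactly supported in the case of tangles. Pulling back the metric turns the minimal surface equation into a smooth equation in our norms. Since $J$ is Fredholm of index zero, the proof of Proposition~\ref{strata} applies, provided that a Jacobi field in the cokernel which annihilates all boundary perturbations must vanish.

For tangles this is \eqref{UC}, because each component of a filling has a boundary arc which we may move. For ideal links, the filling is smooth up to the boundary \cite{MK,JX}. A decaying Jacobi field has leading term $x^2\psi_0$, where $x$ is a boundary defining function. Pairing with boundary perturbations gives $\psi_0=0$. The field then vanishes to infinite order, and so vanishes by Mazzeo's unique continuation theorem at infinity \cite{Mazzeo}. This is the argument used in \cite{Fine} to prove that the moduli space is smooth.

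By the Sard--Smale theorem, the boundaries whose fillings with $\chi\geq-n$ are non-degenerate and $n'$-regular are dense, for all $n$ and $n'$. When $n'$ is large compared with $n$, Lemma~\ref{ends} and Proposition~\ref{bubble} show that they form an open set and that each has finitely many such fillings.
\end{proof}

\subsection{The gluing theorem}

\begin{proposition}\label{glue}
Let $L$, $T$ and $T'$ be as in Lemma~\ref{generic}, and fix $n$. For large $R$ and small $\varepsilon$, the links $\Gamma_R$ and $\Gamma^\varepsilon$ are $n$-generic. Their fillings of order at most $n$ are as follows.
\begin{enumerate}
\item Those of $\Gamma_R$ correspond bijectively to those of $L$, preserving $\chi$ and the index.
\item Those of $\Gamma^\varepsilon$ correspond bijectively to pairs $(S,S')$ of fillings of $T$ and $T'$ of the same type, with the corresponding bound on $\chi(S)+\chi(S')$. The Euler characteristic is $\chi(S)+\chi(S')-2$ and the index is $\ind S+\ind S'$.
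\end{enumerate}
The double points also correspond, and their tangent planes converge.
\end{proposition}

\begin{proof}
Given limiting fillings, cut off their graphing functions at distance $R/2$, or at $|x|=\sqrt\varepsilon$. This gives surfaces with boundary $\Gamma_R$ or $\Gamma^\varepsilon$ whose mean curvature tends to zero in our norm.

Their Jacobi operators are uniformly invertible. If not, there are fields $\xi_i$ of norm one with $J\xi_i\to0$. By the Schauder estimates, $\sup|\xi_i|/\rho$ is bounded away from zero. By the barrier $b$ or $b_1$, the same is true of the supremum over the cores. The limit on some core is then a non-zero Jacobi field of size $O(\rho)$, which contradicts non-degeneracy. The contraction mapping theorem now gives a minimal surface which is non-degenerate, and is unique in a ball of fixed radius in our norm. It is embedded on the end or neck, so its double points are those of the limiting fillings.

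The Morse index is the number of eigenvalues greater than $1$ of the compact self-adjoint operator $\mu\eta(J+\mu\eta^2)^{-1}\eta$. The barriers $b_{\pm1}$ show that a solution with source in one core tends to zero on the other. With elliptic estimates on the cores, this shows that these operators converge in norm to the direct sum of the limiting ones. The limits do not have $1$ as an eigenvalue, so the indices add.

Conversely, take any sequence of fillings of order at most $n$. By Lemma~\ref{ends} it has a subsequence converging to limiting fillings, which have the same type in case~2. These are regular, so the convergence on the cores is smooth, by Proposition~\ref{bubble}. Together with the estimate on the end or neck, this places the surfaces in the ball where uniqueness holds.
\end{proof}

\subsection{The skein relation}

Let $\mathscr R=\Z[a^{\pm2}]((U^{-1}))$, an integral domain. For a generic tangle, let $Z_i\in\mathscr R$ be the sum of $(-1)^{\ind}U^\chi\prod w_p$ over its fillings of type $C_i$. By Proposition~\ref{glue} and Corollary~\ref{invariant},
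\[
Z(T\cup T')=U^{-2}\big(Z_1(T)Z_1(T')+Z_2(T)Z_2(T')\big).
\]
Choose generic inner tangles $T_+,T_-,T_0$ representing the two crossings and their oriented smoothing. The three vectors $(Z_1,Z_2)\in\mathscr R^2$ are linearly dependent. So there are $r_+,r_-,r_0\in\mathscr R$, not all zero, such that every skein triple satisfies
\[
r_+Z(L_+)+r_-Z(L_-)+r_0Z(L_0)=0.
\]
Apply this to the triples $(\bigcirc,\bigcirc,\bigcirc\sqcup\bigcirc)$ and $(\bigcirc\sqcup\bigcirc,H_-,\bigcirc)$. Corollary~\ref{invariant} gives
\[
r_++r_-+Ur_0=0,\qquad U^2r_++U^2\omega_-r_-+Ur_0=0.
\]
Since $U^2\omega_--1=a^{-2}(U^2-1)$, we find $r_-=-a^2r_+$ and $r_0=-(1-a^2)U^{-1}r_+$. In particular $r_+\neq0$, and
\[
Z(L_+)-a^2Z(L_-)=(1-a^2)U^{-1}Z(L_0).
\]
This is the HOMFLYPT skein relation. Since $Z(\bigcirc)=U$, we have $Z=\P$. Evaluating on the positive Hopf link gives $U^2\omega_+=a^2U^2+1-a^2$, that is,
\[
\omega_+=a^2(1-t)+t.
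\]
So $w_p$ is the factor appearing in \eqref{formula}. Parts 1 and 2 of Theorem~\ref{main} now follow from Lemma~\ref{generic} and the first part of Proposition~\ref{glue}.

\section{The weights and some consequences}\label{consequences}

\subsection{The series \texorpdfstring{$N_\theta$}{N}}\label{weights}

We prove the last sentence of Theorem~\ref{main}. The transverse pairs form two connected components, according to the sign of the intersection. Each contains pairs which are complex for an orthogonal complex structure.

\paragraph{$N_1=N_2=0$.} For a complex pair, Wirtinger's inequality shows that a filling of $\Gamma_\theta$ in the unit ball has area at least $2\pi$. The first variation formula gives area at most $2\pi$, with equality only if the conormal is radial. By unique continuation, the discs are the only filling. Now if there are no bubbles of genus $h$ then, by \S\ref{hopf}, $N_h$ is constant on each component, and hence zero. By Lemma~\ref{bad-angles} this applies for $h=1,2$.

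\paragraph{$N_0=1$.} By Lemma~\ref{bad-angles}, $\B_0$ has codimension two. So $N_0$ takes a single value $N_0^\pm$ on each component. Consider immersed annuli converging to a pair of discs with a fold. At a fold $P_+\neq Q_+$ and $P_-\neq Q_-$. The limits of the twistor lifts are connected, so $k_\pm\geq1$. Now \eqref{degrees} forces $k_+=k_-=1$, and so the annuli have $d=0$.

For a short arc crossing the fold, it follows that $e(\gamma)$ is an integer multiple of $t$ modulo $t^2$. Since $m(\gamma)=0$, the product of the weights of the two new double points is independent of $a$ modulo $t^2$. But its coefficient of $a^{\mp2}t$ is $1-N_0^\pm$. Hence $N_0^\pm=1$.

\paragraph{$N_\theta$ is a polynomial.} Let $\theta\notin\B$. Take any sequence of connected fillings of $\Gamma_\theta$, with no bound on the genus, and pass to a varifold limit.

At a point $x\in\Gamma_\theta$ we have $\ell_x<3\pi$, so the density is less than $3/2$. Since $\Gamma_\theta$ lies on a sphere, a tangent cone at $x$ lies in a wedge, and so is a sum of half-planes \cite[Part~II, \S5]{Allard}. Their number is odd, because the boundary mod $2$ is $\Gamma_\theta$. So there is exactly one.

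At interior points other than the centre, the density is less than $2$. If it is $2$ at the centre, then the limit is a cone and so is the pair of discs. Proposition~\ref{bubble} would then give $\theta\in\B$. So the density is less than $2$ throughout the interior. By \eqref{mod2} and Allard's theorems, the convergence is smooth everywhere. The genus of the connected fillings is therefore bounded.\qed

\subsection{Proof of Corollary~\ref{knots}}

For a knot, a filling of genus $g$ has $U^\chi=Ut^g$. Also $z^2=t(a^{-1}-a)^2$. Modulo $t^4$, Theorem~\ref{main} reads
\[
P_K\equiv\sum_\Sigma(-1)^{\ind\Sigma}\,t^{g(\Sigma)}a^{2d(\Sigma)}(1-t)^{\#\{\text{double points of }\Sigma\}}.
\]
The coefficients of $t^0$ and $t^1$ give parts 1 and 2.

For the right-handed trefoil,
\[
P_K=2a^2-a^4+a^2z^2=t+2a^2(1-t)-a^4(1-t).
\]
Part 2 gives $n_{1,2}=1+\delta_2$. A disc with $d=2$ has an even number of double points, so $n_{1,2}$ is odd. The conjectured value is the coefficient of $z^2a^6$, which is zero. This proves part~3.

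Each double point has weight $a^{\pm2}(1-t)$ plus a polynomial in $t$. In a product of such weights, the coefficient of $a^4$ is divisible by $(1-t)^2$ in $\Z[t]$. If the trefoil had only finitely many fillings, the same would be true of $P_K$. But its coefficient of $a^4$ is $-(1-t)$. So there are infinitely many fillings, and their genus is unbounded by part~1 of Theorem~\ref{main}. The left-handed trefoil follows by reflection.\qed

\subsection{Proof of Corollary~\ref{unlink}}

For the first link, take a generic perturbation of two tiny circles near opposite poles. As in Corollary~\ref{invariant}, it has no connected filling.

For the second, start with a totally geodesic $\H^2$, with polar coordinates $(r,\vartheta)$ in the disc model. Its Jacobi fields are pairs of solutions of $\Delta\xi=2\xi$. One of them is
\[
\xi=\frac{1}{1-r^2}\Big(2r\sin\vartheta,\ \ r^2(3-r^2)\cos2\vartheta-\tfrac12(1+r^2)\Big).
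\]
It has exactly two zeros. Both are non-degenerate and lie on the diameter $\sin\vartheta=0$. Its boundary value is proportional to $(\sin\vartheta,\ \cos2\vartheta-\frac12)$, which is nowhere zero and has winding number zero.

Push $\del\H^2$ off itself by a small multiple of this boundary value. The two circles form an unlink, which we perturb to be generic. By Lemma~\ref{ends} and the stability of $\H^2$, each component has just one filling of genus at most two. These are discs of index zero, and they meet in two points of opposite sign. Since $\P=U^2$, Theorem~\ref{main} gives
\[
1\equiv(1-t)^2+\sum_{\Sigma\text{ connected}}(-1)^{\ind\Sigma}\,t^{g(\Sigma)+1}a^{2d(\Sigma)}(1-t)^{\#\{\text{double points of }\Sigma\}}\pmod{t^3}.
\]
The coefficient of $a^0t$ shows that the signed number of annuli with $d=0$ is $2$. Each of these annuli has an even number of double points. The coefficient of $a^0t^2$ then shows that the number of connected genus one fillings with $d=0$ is odd.\qed

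\end{document}
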